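\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,width=15.1cm,height=22.7cm]{geometry}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\Ical{\mathcal{I}}
\def\poly{\operatorname{poly}}
\def\wt{\operatorname{wt}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Division-free complexity]{Division-free complexity,\\
cyclotomic quotients, and algebraic proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of V.~Strassen, divisions can be removed at polynomial cost
from an arithmetic circuit computing a polynomial of moderate degree.
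In 1987, E.~Kaltofen asked whether the restriction on the degree can be dropped.

We show that it cannot, unless the polynomial hierarchy collapses.
The hard polynomials are univariate, have positive coefficients,
and can be computed quickly using one division and no subtraction.
Under an exponential-time hypothesis, the gap is exponential.

Over $\FF_2$, we prove that exact division by $x^{2^n}-x$
can be removed at polynomial cost if and only if
the Ideal Proof System is polynomially bounded.

For circuits with integer scalars, we also use Witt vectors
to obtain an unconditional gap of $s$ versus $s^{3/2-o(1)}$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Any polynomial can be computed by additions, subtractions, and multiplications.
How much can be gained by allowing division as well?
In 1973, V.~Strassen~\cite{Strassen} showed that the gain is at most polynomial
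as long as the degree is polynomially bounded.
A circuit of size~$s$ can however reach degree~$2^s$,
and in that range his simulation has exponential cost.
E.~Kaltofen~\cite{Kaltofen} asked whether polynomial cost can always be achieved.
P.~Dutta, G.~Jindal, A.~Pandey, and A.~Sinhababu~\cite{DJPS}
proved that it can when the divisor has low degree, and left the general case open.

The question belongs to a program of
S.~Fomin, D.~Grigoriev, and G.~Koshevoy~\cite{FGK},
who compared the four models obtained by allowing or forbidding
subtraction and division.
These models are linked by four inclusions, each adding a single operation.
For three of them, an exponential gap is known \cite{FGK,JS,Valiant}.
In particular, it is shown in~\cite{FGK} that division is exponentially powerful
when subtraction is forbidden.
Kaltofen's question concerns the fourth inclusion.

We answer it in the negative, assuming that the polynomial hierarchy does not collapse.
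A single division, applied to two polynomials computed by additions and multiplications,
can outperform every division-free circuit of polynomial size,
no matter how many subtractions the latter uses.
A stronger assumption makes the gap exponential.

The reason is that a division-free circuit for $P/Q$
is a \emph{certificate} of the fact that $Q$ divides~$P$,
and this certificate can be checked by a single random evaluation.
A circuit with division certifies nothing of the kind.
Since divisibility is $\mathbf{coNP}$-hard, as D.~Plaisted
\cite{Plaisted-77,Plaisted-84} discovered,
short certificates cannot be expected to exist in all cases.

This connection with proofs can be made exact.
Over~$\FF_2$, Kaltofen's question for the divisors $x^{2^n}-x$
turns out to be \emph{equivalent} to the main open problem about
the Ideal Proof System of J.~Grochow and T.~Pitassi~\cite{GP}:
does every unsatisfiable formula have a short refutation in that system?

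Our superpolynomial lower bounds are conditional,
and they do not single out explicit polynomials.
Over~$\CC$, an unconditional bound would separate Valiant's classes
of unbounded degree, see Remark~\ref{rem:needed}.
In the model of~\cite{FGK}, where the scalars are integers,
we do obtain an unconditional polynomial gap, by a different method.

Section~\ref{sec:complexity} fixes the terminology and surveys earlier work.
The results are stated in Section~\ref{sec:main}.
Sections~\ref{sec:quotients}--\ref{sec:certificates}
contain the construction of the hard polynomials and the proof of their hardness.
The divisors $x^{2^n}-x$ are treated in Section~\ref{sec:ips},
and the unconditional gap in Section~\ref{sec:witt}.

\section{Computational complexity}
\label{sec:complexity}

An \emph{arithmetic circuit} over an integral domain~$K$
starts from variables and from arbitrary scalars in~$K$.
Each gate applies one of the operations $+,-,*,/$
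to two previously available rational functions, never dividing by the zero function.
The \emph{size} of a circuit is its number of gates.
There is no restriction on degrees.
We write $\poly(n)$ for a quantity bounded by a polynomial in~$n$.

Following~\cite{FGK}, we speak of \emph{ordinary}, \emph{ring},
\emph{subtraction-free}, and \emph{semiring} complexity
when the set of allowed operations is, respectively,
\[
\{+,-,*,/\},\qquad \{+,-,*\},\qquad \{+,*,/\},\qquad \{+,*\}.
\]
Unless $K$ is specified, the scalars are integers
(positive integers in the last two models).
Let $R_K(f)$ denote the ring complexity of a polynomial $f$ over~$K$.
For $f\in\ZZ[x]$, this refers to the image of $f$ in~$K[x]$.
Thus $R_K(f)\le R_\ZZ(f)$.

By keeping track of numerators and denominators, one can postpone
all divisions to the last gate while increasing the size by a constant factor.
Kaltofen's question therefore takes the following form.

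\begin{problem}[\cite{Kaltofen}; cf.\ \cite{DJPS}]
\label{problem:division}
Let $P$ and $Q$ be polynomials of ring complexity at most~$s$ such that $Q$ divides~$P$.
Is the ring complexity of $P/Q$ at most $\poly(s)$?
\end{problem}

\begin{example}
\label{example:known}
Over a field, two upper bounds are known:
\begin{equation}
\label{eq:known}
R_K(P/Q)\le\poly(s+\deg(P/Q)),\qquad R_K(P/Q)\le\poly(s+\deg Q).
\end{equation}
The first one is Strassen's theorem~\cite{Strassen},
extended to finite fields by P.~Hrube\v s and A.~Yehudayoff~\cite{HY}.
The second one is proved in~\cite{DJPS}.
\end{example}

\begin{example}
Lower bounds are known for some related operations.
R.~Lipton and L.~Stockmeyer~\cite{LS} showed that $x^{2^n}-1$
has factors of exponential complexity over~$\CC$.
These do not come with easy complementary factors,
so they do not settle Problem~\ref{problem:division}.
The conditional lower bounds in~\cite{DJPS} concern truncations of power series,
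as opposed to exact quotients.
\end{example}

We next describe our hypotheses.
In a \emph{Merlin--Arthur protocol}, Merlin sends a message
and Arthur checks it by a randomized algorithm.
On a positive instance, some message must be accepted with probability at least~$2/3$.
On a negative instance, every message must be accepted with probability at most~$1/3$.
Protocols running in polynomial time define the class~$\mathbf{MA}$.
We use two statements:
\begin{itemize}
\item[(H)] $\mathbf{coNP}\not\subset\mathbf{MA}$;
\item[(EH)] for some $\delta>0$, unsatisfiability of 3-CNF formulas in $n$ variables
has no Merlin--Arthur protocol running in time $O(2^{\delta n})$.
\end{itemize}
If (H) fails, then the polynomial hierarchy collapses to its second level~\cite{BHZ}.
Statement (EH) is the Merlin--Arthur form of the exponential time hypothesis.
(It should be distinguished from the \emph{strong} form,
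which was refuted by R.~Williams~\cite{Williams}.)

\begin{remark}
\label{rem:needed}
A negative answer to Problem~\ref{problem:division} over~$\CC$ implies
$\mathbf{VP}_{\mathrm{nb}}\ne\mathbf{VNP}_{\mathrm{nb}}$,
the version of Valiant's conjecture without degree bounds~\cite{Malod}.
To see this, let $f=P/Q$ and $d=2^s\ge\deg f$.
After a shift and a rescaling, $Q(0)=1$.
The polynomial
\[
g=P\sum_{i=0}^{d}(1-Q)^i=f\cdot\bigl(1-(1-Q)^{d+1}\bigr)
\]
has ring complexity $O(s)$, and agrees with $f$ in degrees at most~$d$.
Take $N=2^t>\max(d,\deg g)$ with $t=O(s)$,
and let $\omega$ be a primitive $N$th root of unity. Then
\[
f(x)=\frac1N\sum_{j=0}^{N-1} g(\omega^jx)\sum_{i=0}^{d}\omega^{-ij}.
\]
The $j$th summand is computed from $x$ and the binary digits of~$j$
by a division-free circuit of size~$O(s)$.
So exact quotients belong to $\mathbf{VNP}_{\mathrm{nb}}$.
\end{remark}

\section{Main results}
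\label{sec:main}

\subsection*{Superpolynomial and exponential gaps}

We call $K$ \emph{admissible} if either
\begin{itemize}
\item $K=\ZZ$, or $K$ is a finite field; or
\item $K$ is a field of characteristic~$0$,
and the generalized Riemann hypothesis (GRH) holds.
\end{itemize}
As usual, GRH serves only to dispose of the scalars.
It is not needed in the model of~\cite{FGK}.

\begin{theorem}
\label{th:main}
Let $K$ be admissible.
There are polynomials $f_n\in\ZZ[x]$ of degree $2^{O(n\log n)}$,
with positive coefficients of $\poly(n)$ bits, such that:
\begin{itemize}
\item[(a)] $f_n$ is the quotient of two polynomials
computed from $1$ and~$x$ by $\poly(n)$ additions and multiplications;
\item[(b)] if {\rm (H)} holds, then $R_K(f_n)$ is not bounded by any polynomial in~$n$;
\item[(c)] if {\rm (EH)} holds, then $R_K(f_n)\ge 2^{\varepsilon n}$
for some $\varepsilon>0$ and infinitely many~$n$.
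\end{itemize}
\end{theorem}

Thus the answer to Problem~\ref{problem:division} is \emph{no},
unless the polynomial hierarchy collapses.
Under the same assumption, ring complexity and subtraction-free complexity
are incomparable: the gap in the opposite direction is established in~\cite{FGK}.

The same phenomenon occurs for integers.
Let $\tau(a)$ be the least number of additions, subtractions, and multiplications
that produce $a$ from~$1$.

\begin{theorem}
\label{th:integers}
Assume {\rm (H)}. Then no polynomial in $\tau(a)+\tau(b)$
bounds $\tau(a/b)$ for all positive integers $a,b$ such that $b$ divides~$a$.
\end{theorem}

\subsection*{Division by $x^{2^n}-x$}

Over $\FF_2$, we can say more.
First, both bounds in \eqref{eq:known} are optimal up to the choice of the polynomial.

\begin{theorem}
\label{th:tight}
Assume {\rm (EH)}. For some $\varepsilon>0$ and infinitely many~$n$,
there is a multiple $P\in\FF_2[x]$ of $x^{2^n}-x$ such that
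\[
\deg P\le 2^n\poly(n),\qquad R_{\FF_2}(P)\le\poly(n),\qquad
R_{\FF_2}\Bigl(\frac{P}{x^{2^n}-x}\Bigr)\ge 2^{\varepsilon n}.
\]
\end{theorem}

Second, for these divisors we identify the exact hypothesis behind the lower bound.
The Ideal Proof System is recalled in Section~\ref{sec:ips}.

\begin{theorem}
\label{th:ips}
The following are equivalent:
\begin{itemize}
\item[(i)] for all $n\ge1$ and all multiples $P\in\FF_2[x]$ of $x^{2^n}-x$, we have
\[
R_{\FF_2}\Bigl(\frac{P}{x^{2^n}-x}\Bigr)\le\poly(n+R_{\FF_2}(P));
\]
\item[(ii)] the Ideal Proof System over $\FF_2$ is polynomially bounded.
\end{itemize}
\end{theorem}

\subsection*{An unconditional gap}

Our last result requires no hypothesis.

\begin{theorem}
\label{th:witt}
There are polynomials $h_n\in\ZZ[x]$ whose ordinary complexity is $O(n^2\log^3 n)$
while $R_\ZZ(h_n)=\Omega(n^3/\log n)$.
The upper bound only uses divisions by powers of~$2$.
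\end{theorem}

\section{Formulas and cyclotomic quotients}
\label{sec:quotients}

In this section, we attach to each formula a subtraction-free rational function
whose poles record the satisfying assignments.
The encoding of assignments by orders of roots of unity is due to
Plaisted \cite{Plaisted-77,Plaisted-84},
who used it to prove hardness of divisibility problems for products of sparse polynomials.
We give a self-contained account of the variant that we need.

Let $\varphi$ be a 3-CNF formula in the variables $z_1,\dots,z_n$ with $m$ clauses.
Each clause involves one, two, or three distinct variables.
We assume that no clause is repeated, so $m=O(n^3)$.
To the $j$th clause we associate its \emph{clause polynomial}~$g_j(z)$.
This is the product of the factors $1-z_i$ over the positive literals of the clause
and the factors $z_i$ over its negative literals.
On $\{0,1\}^n$, it equals $1$ where the clause is violated, and $0$ elsewhere.
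Write
\begin{equation}
\label{eq:u}
u(z)=\sum_{j=1}^m g_j(z)-1=\sum_{I\subset\{1,\dots,n\}} c_I\prod_{i\in I}z_i\,.
\end{equation}
Then $c_I\in\ZZ$ and $\sum_I|c_I|\le 8m+1$.
An assignment $a\in\{0,1\}^n$ satisfies $\varphi$ if and only if $u(a)<0$.

Fix $K$, and let $p_1,\dots,p_n$ be the first $n$ odd primes
different from the characteristic of~$K$. Set
\[
M=p_1\cdots p_n=2^{O(n\log n)},\qquad M_I=\prod_{i\notin I}p_i\,.
\]
We use the notation $[N]=1+x+\cdots+x^{N-1}$.

\begin{definition}
\label{def:F}
Let $F_\varphi=P_\varphi/Q_\varphi$, where
\[
P_\varphi=\prod_{c_I>0}[M_I]^{c_I},\qquad
Q_\varphi=\prod_{c_I<0}[M_I]^{-c_I}.
\]
\end{definition}

Both polynomials are monic. The identities
\begin{equation}
\label{eq:doubling}
[2N]=[N]\,(1+x^N),\qquad [N+1]=1+x\,[N]
\end{equation}
compute $[N]$, together with~$x^N$, by $O(\log N)$ additions and multiplications.
So $P_\varphi$ and $Q_\varphi$ have $\{+,*\}$-circuits of size $\poly(n)$
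with inputs $1$ and~$x$.
These circuits can be constructed from $\varphi$ in polynomial time.

\begin{lemma}
\label{lem:divides}
Let $k$ be a field in which $M\ne0$.
Then $Q_\varphi$ divides $P_\varphi$ in $k[x]$ if and only if
$\varphi$ has no satisfying assignment other than possibly $(1,\dots,1)$.
\end{lemma}

\begin{proof}
We work in the algebraic closure of~$k$.
The roots of $[M_I]$ are simple; they are the elements $\zeta\ne1$ with $\zeta^{M_I}=1$.
In particular, every pole of $F_\varphi$ is an $M$th root of unity other than~$1$.

Let $\zeta\ne1$ have order $d$ dividing~$M$.
Define $a\in\{0,1\}^n$ by setting $a_i=0$ if $p_i$ divides~$d$, and $a_i=1$ otherwise.
Then $\zeta^{M_I}=1$ if and only if $a_i=1$ for all $i\in I$.
The order of vanishing of $F_\varphi$ at $\zeta$ is therefore
\[
\sum_I c_I\prod_{i\in I}a_i=u(a).
\]
It is negative if and only if $a$ satisfies~$\varphi$.
As $d$ runs over the divisors of $M$ greater than~$1$,
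the vector $a$ runs over all assignments except $(1,\dots,1)$.
\end{proof}

If $\varphi$ is unsatisfiable, then $F_\varphi\in\ZZ[x]$,
by Lemma~\ref{lem:divides} and because $Q_\varphi$ is monic.

\begin{example}
Let $\varphi=z_1\wedge z_2\wedge(\neg z_1\vee\neg z_2)$, with $p_1=3$ and $p_2=5$.
Then $u=1-z_1-z_2+z_1z_2$, and
\[
F_\varphi=\frac{[15]\,[1]}{[5]\,[3]}=x^8-x^7+x^5-x^4+x^3-x+1.
\]
\end{example}

Negative coefficients are easily removed.

\begin{lemma}
\label{lem:positive}
Let $\varphi$ be unsatisfiable. Put $D=(8m+1)M$, $t=2(8m+1)$, and
\[
f_\varphi=F_\varphi+2D^t\,[D].
\]
Then $f_\varphi$ has degree $D-1$, and all its coefficients lie between $D^t$ and $3D^t$.
It is a quotient of two polynomials computed from $1$ and $x$
by $\poly(n)$ additions and multiplications. Moreover,
\begin{equation}
\label{eq:F-vs-f}
R_K(F_\varphi)\le R_K(f_\varphi)+\poly(n).
\end{equation}
\end{lemma}

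\begin{proof}
We have $\deg F_\varphi\le\deg P_\varphi<D$.
Since $[N]=(1-x^N)/(1-x)$, the polynomial $F_\varphi$ is a product
of at most $t$ power series of the form $(1-x^N)^{\pm1}$.
Each of them has coefficients in $\{0,1,-1\}$.
For $j<D$, the coefficient of $x^j$ in $F_\varphi$
thus has absolute value at most $(j+1)^t\le D^t$. This gives the first claim.

By \eqref{eq:doubling} and binary expansion of~$D$, the polynomial $2D^t[D]$
is computed from $1$ and $x$ by $\poly(n)$ additions and multiplications.
This yields \eqref{eq:F-vs-f}.
It also yields the second claim, since
$f_\varphi=(P_\varphi+2D^t[D]\,Q_\varphi)/Q_\varphi$.
\end{proof}

\section{Circuits as certificates}
\label{sec:certificates}

We now turn a small division-free circuit for $F_\varphi$
into a short certificate of unsatisfiability.
The idea of checking an algebraic certificate by identity testing is borrowed from
T.~Pitassi~\cite{Pitassi} and Grochow--Pitassi~\cite{GP},
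who applied it to Nullstellensatz certificates.

The scalars of a circuit may be too complicated to be written down,
so we first pass to a finite field.
The \emph{weight} $\wt(g)$ of an integer polynomial~$g$
is the sum of the absolute values of its coefficients.
It is subadditive and submultiplicative. In particular,
\begin{equation}
\label{eq:weights}
\wt(P_\varphi),\ \wt(Q_\varphi)\le M^{8m+1}.
\end{equation}

\begin{theorem}[{P.~B\"urgisser \cite[Section~4]{Burgisser}}]
\label{th:burgisser}
Assume GRH.
Consider a system of integer polynomial equations in $r$ unknowns,
of degree at most~$d$ (where $d\ge r$) and weight at most~$w$.
If it has a complex solution, then the number of primes $p\le X$
for which it has a solution in $\FF_p$ is at least
\[
\frac{\pi(X)}{d^{O(r)}}-\sqrt X\,\log(wX).
\]
Here $\pi(X)$ denotes the number of primes up to~$X$.
\end{theorem}

\begin{lemma}
\label{lem:scalars}
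Let $K$ be admissible, let $\varphi$ be unsatisfiable,
and suppose that $R_K(F_\varphi)\le S$, where $S\ge1$.
Then there is a finite field~$k$, either prime or equal to~$K$, such that
\[
M\ne0 \text{ in } k,\qquad \log|k|\le\poly(n+S),\qquad R_k(F_\varphi)\le S.
\]
\end{lemma}

\begin{proof}
If $K$ is finite, take $k=K$. If $K=\ZZ$, take $k=\FF_2$.

Let $K$ be a field of characteristic~$0$.
A circuit of size at most $S$ uses at most $2S$ scalars.
Replace them by unknowns $y_1,\dots,y_{2S}$.
The resulting circuit computes a polynomial $C\in\ZZ[x,y]$.
By induction on the number of gates, $\deg C\le2^S$ and $\wt(C)\le 2^{2^S}$.
Equate to zero all coefficients of
\[
P_\varphi(x)-Q_\varphi(x)\,C(x,y),
\]
viewed as a polynomial in~$x$.
This system in $y$ is solvable over~$K$, hence over~$\CC$ by the Nullstellensatz.
In view of~\eqref{eq:weights}, Theorem~\ref{th:burgisser} applies with
$r=2S$, $d=2^{S}$, and $\log w\le 2^S+\poly(n)$.
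Take $X=2^{c(n+S)^2}$ with a large constant~$c$.
Then the system is solvable modulo more than $n$ primes $p\le X$.
One of them does not divide~$M$, and we take $k=\FF_p$.
\end{proof}

Let $\rho(n)$ be the maximum of $R_K(F_\varphi)$
over the finitely many unsatisfiable formulas~$\varphi$ in $n$ variables.

\begin{proposition}
\label{prop:protocol}
Let $K$ be admissible.
Let $S(n)$ be a positive integer computable in time $\poly(n)$,
and suppose that $\rho(n)\le S(n)$ for all large~$n$.
Then unsatisfiability of 3-CNF formulas in $n$ variables has a Merlin--Arthur protocol
running in time $O((n+S(n))^c)+\poly(n)$, where $c$ depends only on~$K$.
\end{proposition}

\begin{proof}
Small values of $n$ are handled by exhaustive search. Write $S=S(n)$.
Merlin sends a field~$k$, either prime or (if $K$ is finite) equal to~$K$,
whose size obeys the bound in Lemma~\ref{lem:scalars}.
He also sends a division-free circuit over $k$ with at most $S$ gates.
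Let $C\in k[x]$ be the polynomial that it computes.
Arthur checks that the message has this form, that $M\ne0$ in~$k$,
and that $(1,\dots,1)$ does not satisfy~$\varphi$.
He then tests the identity
\begin{equation}
\label{eq:test}
P_\varphi=Q_\varphi\, C.
\end{equation}
Both sides have degree at most $\Delta=2^S+(8m+1)M$.
So it suffices to evaluate the circuits at a random element
of an extension of $k$ with at least $10\Delta$ elements.
Constructing the extension and performing the evaluation
take randomized time $\poly(n+S)$.

If $\varphi$ is unsatisfiable, Lemma~\ref{lem:scalars} provides a message
that passes all the checks.
Suppose that $\varphi$ is satisfiable and the preliminary checks succeed.
By Lemma~\ref{lem:divides}, $Q_\varphi$ does not divide $P_\varphi$ in~$k[x]$.
Hence \eqref{eq:test} fails for every polynomial~$C$,
and Arthur detects this with probability at least~$2/3$.
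\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For each $n$, choose a formula $\varphi$ attaining the maximum~$\rho(n)$,
and set $f_n=f_\varphi$.
Lemma~\ref{lem:positive} gives the bounds on the degree and the coefficients,
as well as part~(a).
It also gives $R_K(f_n)\ge\rho(n)-\poly(n)$.

If $R_K(f_n)$ is polynomially bounded, then so is $\rho(n)$.
Proposition~\ref{prop:protocol} then places a $\mathbf{coNP}$-complete problem
in~$\mathbf{MA}$. This proves~(b).

For (c), let $\delta$ be as in (EH), and pick a rational $\gamma$ with $0<\gamma<\delta/c$.
Applying Proposition~\ref{prop:protocol} with $S(n)=2^{\lceil\gamma n\rceil}$,
we see that $\rho(n)>2^{\gamma n}$ for infinitely many~$n$.
Any positive $\varepsilon<\gamma$ will do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:integers}]
Write $P=P_\varphi$ and $Q=Q_\varphi$, and set $H=\wt(P)\wt(Q)^{\deg P}$.
By~\eqref{eq:weights}, we can compute $t\le\poly(n)$ such that $B=2^{2^t}$ exceeds~$H$.
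The positive integers $a=P(B)$ and $b=Q(B)$ are then computed from $1$
by explicit division-free circuits of size $\poly(n)$.

We claim that $b$ divides $a$ if and only if $Q$ divides~$P$.
We may assume that $e=\deg Q\ge1$.
Let $V\in\ZZ[x]$ be the remainder of $P$ modulo~$Q$, so that $a\equiv V(B)\pmod b$.
Long division takes at most $\deg P$ steps,
each of which multiplies the weight by at most $\wt(Q)$. Thus $\wt(V)\le H<B$.
If $V\ne0$, then its leading term dominates the others at~$B$, and we get
\[
0<|V(B)|\le HB^{e-1}<B^e\le b.
\]
The claim follows.

Suppose that $\tau(a/b)$ is polynomially bounded whenever $b$ divides~$a$.
For an unsatisfiable~$\varphi$, Merlin sends a circuit of size $\poly(n)$
computing $v=a/b$ from~$1$.
Arthur checks that $(1,\dots,1)$ does not satisfy~$\varphi$,
and tests the equality $a=bv$ modulo a random prime of $\poly(n)$ bits~\cite{Schonhage}.
By the claim and Lemma~\ref{lem:divides}, this protocol is correct, contradicting~(H).
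\end{proof}

\section{Division and the Ideal Proof System}
\label{sec:ips}

This section contains the proofs of Theorems~\ref{th:tight} and~\ref{th:ips}.
Both use the identification of the Boolean cube with the field
$E=\FF_q$, where $q=2^n$.
This converts multivariate polynomials into univariate ones,
a device familiar from cryptography~\cite{KS}.
The point is that it also converts the $n$ equations $z_i^2=z_i$
into the single equation $W(x)=0$, where
\[
W(x)=x^q-x,
\]
and that the conversion is efficient in both directions.
All circuits in this section are division-free.

\subsection*{Passing between the cube and the field}

Fix a basis $e_1,\dots,e_n$ of $E$ over~$\FF_2$.
Let $e_1^*,\dots,e_n^*$ be the dual basis with respect to the trace form. Set
\[
X(z)=\sum_{i=1}^n e_iz_i,\qquad
b_i(x)=\sum_{j=0}^{n-1}(e_i^*x)^{2^j},\qquad b=(b_1,\dots,b_n).
\]
For $\alpha\in E$, the value $b_i(\alpha)$ is the trace of $e_i^*\alpha$.
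So $X:\{0,1\}^n\to E$ and $b:E\to\{0,1\}^n$ are mutually inverse bijections.

\begin{lemma}
\label{lem:identities}
The following polynomial identities hold over~$E$:
\begin{align}
\label{eq:to-field}
X(b(x))&=x, &
b_i(x)^2-b_i(x)&=e_i^*\,W(x),\\
\label{eq:to-cube}
W(X(z))&=\sum_{i=1}^n e_i\,(z_i^q-z_i), &
b_i(X(z))-z_i&=\sum_{l=1}^n\sum_{j=0}^{n-1}(e_i^*e_l)^{2^j}\,(z_l^{2^j}-z_l).
\end{align}
\end{lemma}

\begin{proof}
The two sides of the first identity have degree less than $q$ and agree on~$E$.
The others follow from additivity of squaring, from $\alpha^q=\alpha$ for $\alpha\in E$,
and from the relation $\sum_{j}(e_i^*e_l)^{2^j}=\delta_{il}$.
\end{proof}

A polynomial $h$ over $E$ can be written uniquely as $\sum_l e_lh_l$,
with the \emph{coordinates} $h_l$ defined over~$\FF_2$.
The following facts are standard.

\begin{lemma}
\label{lem:circuits}
{\rm (a)} If $R_E(h)\le s$, then the coordinates of $h$
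are computed by a circuit over $\FF_2$ of size $O(n^3(s+1))$.

{\rm (b)} Let $h(y_1,\dots,y_r)$, possibly involving further variables,
have a circuit of size~$s$. Then
\[
h(y)-h(y')=\sum_{i=1}^r(y_i-y_i')\,D_i h,
\]
where the polynomials $D_ih$ are computed by a circuit of size $O(r(s+1))$.
\end{lemma}

\begin{proof}
(a) Compute the coordinates of each gate using the multiplication table of the basis.

(b) Let $D_i$ take the value $1$ at the input $y_i$, and $0$ at all other inputs.
Proceed gate by gate, using the rules $D_i(u\pm v)=D_iu\pm D_iv$ and
$D_i(uv)=v(y)\,D_iu+u(y')\,D_iv$.
\end{proof}

For a formula $\varphi$ with clause polynomials $g_1,\dots,g_m$, put
\[
G_\varphi=\prod_{j=1}^m(1-g_j)\in\FF_2[z].
\]
On $\{0,1\}^n$, this is the indicator function of the satisfying assignments.

\begin{proof}[Proof of Theorem~\ref{th:tight}]
Let $P_1,\dots,P_n\in\FF_2[x]$ be the coordinates of $G_\varphi(b(x))$.
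They have degree at most $3mq$.
By Lemma~\ref{lem:circuits}(a), they have circuits of size $\poly(n)$.
These can be constructed in polynomial time
from $\varphi$ and an irreducible polynomial defining~$E$.

The formula $\varphi$ is unsatisfiable if and only if $G_\varphi(b(x))$ vanishes on~$E$,
that is, if and only if it is divisible by~$W$.
Since $W$ is defined over~$\FF_2$, this means that $W$ divides every~$P_l$.

Suppose that for all large $n$ and all unsatisfiable~$\varphi$,
each $P_l/W$ has ring complexity less than~$2^{\varepsilon n}$.
Let Merlin send an irreducible polynomial of degree~$n$
and circuits for these $n$ quotients.
Arthur verifies them as in the proof of Proposition~\ref{prop:protocol},
in time $\poly(n+2^{\varepsilon n})$.
For a sufficiently small rational $\varepsilon>0$, this contradicts~(EH).
\end{proof}

\subsection*{Algebraic proofs}

\begin{definition}[\cite{GP}]
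The \emph{axioms} of a 3-CNF formula $\varphi$ are its clause polynomials~$g_j$
and the polynomials $z_i^2-z_i$.
A \emph{refutation} of $\varphi$ in the Ideal Proof System over $\FF_2$
is a circuit computing a polynomial $C(z,y)$, with one $y$ variable for each axiom,
such that $C(z,0)=0$ whereas substituting the axioms for the $y$ variables gives~$1$.
The system is \emph{polynomially bounded}
if every unsatisfiable $\varphi$ has a refutation of size $\poly(n)$.
\end{definition}

From now on, a polynomial is \emph{small} if its ring complexity
is polynomially bounded in terms of $n$ and the size of the given circuit or formula.
We say that $h$ lies \emph{effectively} in the ideal generated by $h_1,\dots,h_r$
if $h=\sum_i A_ih_i$ with all $A_i$ small.
Let $\Ical$ be the ideal with generators $z_1^2-z_1,\dots,z_n^2-z_n$.

By Lemma~\ref{lem:circuits}(b) with $y'=0$, a formula has a small refutation
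if and only if $1$ lies effectively in the ideal generated by its axioms.
(For related linearization results, see~\cite{FSTW}.)

\begin{lemma}
\label{lem:ips}
Statement {\rm (ii)} of Theorem~\ref{th:ips} is equivalent to the following:
\begin{itemize}
\item[(iii)] every $G\in\FF_2[z_1,\dots,z_n]$ vanishing on $\{0,1\}^n$
can be written as $\sum_iA_i\,(z_i^2-z_i)$ with $R_{\FF_2}(A_i)\le\poly(n+R_{\FF_2}(G))$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume (iii), and let $\varphi$ be unsatisfiable.
Then $G_\varphi$ lies effectively in~$\Ical$.
A small refutation is obtained from the identity
\[
1=G_\varphi+\sum_{j=1}^m g_j\prod_{l<j}(1-g_l).
\]

Conversely, assume (ii), and let $G$ vanish on $\{0,1\}^n$.
Take a minimal circuit for~$G$, and let $G_v$ be the polynomial computed at its node~$v$.
Over $\FF_2$, we have
\begin{equation}
\label{eq:frobenius}
G_v^2-G_v=G_v(z_1^2,\dots,z_n^2)-G_v(z_1,\dots,z_n).
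\end{equation}
By Lemma~\ref{lem:circuits}(b), this polynomial lies effectively in~$\Ical$.

Introduce a Boolean variable $w_v$ for each node~$v$,
using a single input node for each~$z_i$.
For each gate or scalar, write clauses excluding the incorrect values of~$w_v$,
given the values at the predecessors of~$v$.
Add a clause requiring the output to be~$1$.
The resulting 3-CNF formula is unsatisfiable.
So $1$ lies effectively in the ideal generated by its axioms.

In this representation of~$1$, substitute $w_v=G_v(z)$ for all~$v$.
The axioms $w_v^2-w_v$ become the polynomials~\eqref{eq:frobenius}.
The clause polynomial of a scalar becomes~$0$.
A clause polynomial of a gate becomes a polynomial of bounded degree
in the $G_{v'}$, where $v'$ runs over the one or two predecessors of the gate.
This polynomial vanishes for all Boolean values of its arguments.
Hence it is a combination of the polynomials $G_{v'}^2-G_{v'}$ with small coefficients.
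Finally, the output clause becomes $1-G$. We obtain
\[
1=A\,(1-G)+B,
\]
where $A$ is small and $B$ lies effectively in~$\Ical$.
Consequently $G=A\,(G-G^2)+GB$ lies effectively in~$\Ical$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ips}]
We show that (i) is equivalent to~(iii).
In each direction, it suffices to find the required small polynomials over~$E$.
Indeed, suppose that $h=\sum_i A_ih_i$, where $h$ and the $h_i$ are defined over~$\FF_2$.
Apply to all coefficients an $\FF_2$-linear map $E\to\FF_2$ sending $1$ to~$1$.
This gives a relation of the same form over~$\FF_2$,
and the images of the $A_i$ are small by Lemma~\ref{lem:circuits}(a).

Assume (iii), and let $P\in\FF_2[x]$ be divisible by~$W$.
Then $P(X(z))$ vanishes on $\{0,1\}^n$, and so do its coordinates.
Applying (iii) to them, we get
\[
P(X(z))=\sum_i A_i(z)\,(z_i^2-z_i)
\]
with small $A_i\in E[z]$. Substitute $z=b(x)$. By~\eqref{eq:to-field},
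\[
P(x)=W(x)\sum_i e_i^*\,A_i(b(x)).
\]
Thus $P/W$ is small, proving~(i).

Assume (i), and let $G\in\FF_2[z]$ vanish on $\{0,1\}^n$.
Then $G(b(x))$ vanishes on~$E$, so $G(b(x))=W(x)H(x)$ for some $H\in E[x]$.
The coordinates of $H$ are obtained by dividing those of $G(b(x))$ by~$W$.
Hence $H$ is small, by Lemma~\ref{lem:circuits}(a) and~(i).
Substituting $x=X(z)$, we get
\begin{equation}
\label{eq:G}
G(z)=W(X(z))\,H(X(z))+\bigl(G(z)-G(b(X(z)))\bigr).
\end{equation}
For $1\le j\le n$, the polynomial
\[
z_l^{2^j}-z_l=(z_l^2-z_l)(1+z_l+\cdots+z_l^{2^j-2})
\]
lies effectively in~$\Ical$, by~\eqref{eq:doubling}.
In view of~\eqref{eq:to-cube}, so do $W(X(z))$ and all $b_i(X(z))-z_i$.
By Lemma~\ref{lem:circuits}(b), the same holds for $G(z)-G(b(X(z)))$.
Now \eqref{eq:G} gives~(iii).
\end{proof}

\section{Ring complexity vs.\ ordinary complexity over the integers}
\label{sec:witt}

It remains to prove Theorem~\ref{th:witt}.
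Modulo~$2$, the output of a division-free circuit depends
on only one bit of each scalar.
Division by $2$ gives access to the other bits.
We extract $n$ bits from each of $n^2$ scalars using about $n^2$ gates in total,
and then count.

For $T\in\ZZ[x]$, define $V_0,V_1,\ldots\in\QQ[x]$ recursively by
\begin{equation}
\label{eq:witt}
T(x^{2^j})=\sum_{l=0}^{j}2^l\,V_l^{\,2^{j-l}}\qquad(j\ge0).
\end{equation}
These are the components of the Witt vector whose ghost components are $T(x^{2^j})$.
For example, $V_0=T$ and $V_1=(T(x^2)-T(x)^2)/2$.
The integrality statement below is a special case of Dwork's lemma, see~\cite{Hazewinkel}.

\begin{lemma}
\label{lem:witt}
Each $V_j$ belongs to $\ZZ[x]$, and has degree at most $2^j\deg T$.
The residues of $V_0,\dots,V_{n-1}$ modulo~$2$ determine $T$ modulo~$2^n$.
\end{lemma}

\begin{proof}
For $A,B\in\ZZ[x]$, repeated squaring shows that
\begin{equation}
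\label{eq:lifting}
A\equiv B\pmod 2\quad\Longrightarrow\quad A^{2^r}\equiv B^{2^r}\pmod{2^{r+1}}.
\end{equation}
Suppose that $j\ge1$ and $V_0,\dots,V_{j-1}\in\ZZ[x]$.
For $l<j$, we have $V_l(x^2)\equiv V_l(x)^2\pmod 2$.
Replace $j$ by $j-1$ and $x$ by $x^2$ in~\eqref{eq:witt},
and apply~\eqref{eq:lifting}:
\[
T(x^{2^j})=\sum_{l<j}2^l\,V_l(x^2)^{2^{j-1-l}}
\equiv\sum_{l<j}2^l\,V_l(x)^{2^{j-l}}\pmod{2^j}.
\]
Comparing with~\eqref{eq:witt}, we conclude that $V_j\in\ZZ[x]$.
The degree bound follows from \eqref{eq:witt} by induction.

Now take $j=n-1$ in~\eqref{eq:witt}.
By~\eqref{eq:lifting}, the $l$th summand modulo $2^n$
depends only on $V_l$ modulo~$2$.
So these residues determine $T(x^{2^{n-1}})$, and hence~$T$, modulo~$2^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:witt}]
Let $n\ge2$.
Let $T$ range over the $2^{n^3}$ polynomials $\sum_{i<n^2}t_ix^i$
with $t_i\in\{1,\dots,2^n\}$. Put $D=2^nn^2$ and
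\[
h_T=\sum_{j=0}^{n-1}x^{jD}\,V_j\in\ZZ[x].
\]

We first bound the ordinary complexity of~$h_T$.
The powers $x^{2^j}$ with $j<n$ take $n-1$ squarings.
Over any commutative ring, a polynomial of degree less than $N$
can be evaluated at $N$ points by a circuit of size $O(N\log^3N)$,
see \cite[Sections 8.3 and~10.1]{GG}.
So the $n$ values $T(x^{2^j})$ cost $O(n^2\log^3n)$ gates in total.
We then solve \eqref{eq:witt} for $V_0,\dots,V_{n-1}$ in turn.
Each power $V_l^{2^{j-l}}$ with $l<j$ is the square of one found at the previous step.
This stage therefore takes $O(n^2)$ gates, and its only divisions are by powers of~$2$.
Assembling $h_T$ takes $O(n)$ more gates.

Since $\deg V_j<D$, the residue of $h_T$ modulo $2$
determines those of $V_0,\dots,V_{n-1}$.
By Lemma~\ref{lem:witt}, it determines~$T$.
So the polynomials $h_T$ have $2^{n^3}$ distinct images in~$\FF_2[x]$.

Suppose that $R_\ZZ(h_T)\le S$ for all~$T$.
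Reducing modulo~$2$, we compute each of these images
by a circuit with inputs $0,1,x$ and $S$ gates.
There are at most $(S+3)\,(3(S+3)^2)^S$ such circuits.
Hence $S\log S=\Omega(n^3)$, and $S=\Omega(n^3/\log n)$.
We take for $h_n$ a polynomial $h_T$ of maximal ring complexity.
\end{proof}

\end{document}
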